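\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\p{\partial}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\om{\omega}
\def\R{\mathbb R}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cS{\mathcal S}

\begin{document}
\title{Interactions of Three Quasilinear Progressing Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularities produced when three transversal, piecewise smooth waves of a quasilinear wave system interact, in two or more space dimensions. The incoming waves have jumps in derivatives of high order. We prove that the solution is smooth away from the three fronts and the light cone over their intersection, and we compute its leading singularity on the cone. For the Einstein vacuum equations, three such gravitational waves always produce a new curvature singularity. No symmetry or smallness is assumed.
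\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two transversal progressing waves of a second order hyperbolic equation cross without creating singularities, but three waves may create them. For semilinear equations both halves of this phenomenon are understood. Bony \cite{Bony} and Melrose and Ritter \cite{MR} proved that new singularities can only lie on the light cone over the triple intersection; see \cite{SB1} for nonlinearities which contain derivatives. Rauch and Reed \cite{RR} and Beals \cite{Be2} gave examples in which they do appear. S\'a Barreto and Wang \cite{SW} and S\'a Barreto \cite{SB2} computed their principal symbol for $Pu=f(y,u)$, when $\p_u^3f\ne0$.

The equations of nonlinear acoustics and of general relativity are quasilinear. Their fronts depend on the solution and stop being smooth when they cross. Their nonlinear terms are not of lower order, so the iteration behind the semilinear proofs gains no regularity. Alinhac \cite{Al} treated two conormal waves, and Luk and Rodnianski \cite{LR} treated two impulsive gravitational waves. Chemin studied fully nonlinear interactions up to a finite order of regularity \cite{Ch1}, and data which are singular at one point \cite{Ch2}. To our knowledge, neither half of the semilinear theory was known for three quasilinear waves; see the account in \cite[\S1.2.4]{LV}. In that paper Luk and Van de Moortel construct three colliding impulsive gravitational waves with polarized $U(1)$ symmetry, and they suggest that a weaker singularity emanates from the triple point.

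We prove both halves for quasilinear systems and piecewise smooth incoming waves. If the waves have jumps in their derivatives of orders $k_1,k_2,k_3$, which we assume to be large, the solution is smooth away from the fronts and the cone. On the cone it has a term of order $k_1+k_2+k_3+\frac12$, whose coefficient we compute. When this coefficient vanishes, we show that three Taylor series at the intersection decide whether there is a new wave, and what its order is. For the Einstein vacuum equations the coefficient never vanishes identically. This establishes the phenomenon suggested in \cite{LV} for weak discontinuities, without symmetry. Impulsive waves, which have $k_j=1$, are not covered.

Wave interactions have also been used to solve inverse problems, starting with the work of Kurylev, Lassas and Uhlmann \cite{KLU}; see \cite{KLOU,UW} for the Einstein equations. Those papers find the singularities of the terms of an expansion in the amplitudes of the incoming waves. Our results concern the solution itself.

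\section{The Framework of the Problem and Examples}\label{frame}

We work near a point $q\in\R^n$, $n\ge3$, and shrink the neighborhood when necessary. The equation is
\begin{equation}\label{eq}
\cP(u):=g^{\mu\nu}(y,u)\p_\mu\p_\nu u-F(y,u,\p u)=0,\qquad u\in\R^N.
\end{equation}
Here $g$ is smooth and has signature $(-,+,\dots,+)$, and $F$ is smooth and is a polynomial of degree at most two in $\p u$. We denote its quadratic part by $F_2$.

Let $u_0$ be a smooth solution. Let $\{y_j=0\}$, $j=1,2,3$, be smooth hypersurfaces through $q$ which are characteristic for $g(y,u_0)$ and have independent normals. We take $y_j$ to increase toward the future, and we set $y'=(y_1,y_2,y_3)$ and $\Gamma=\{y'=0\}$.

After multiplying the $y_j$ by positive functions, we may assume that $g^{-1}(dy_i,dy_j)=-3/2$ on $\Gamma$ for $i\ne j$. Choose the remaining coordinates $z\in\R^{n-3}$ so that $dz$ is orthogonal to the $dy_j$ on $\Gamma$, and so that $q=0$. Write
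\[
y_j=t-x\cdot\om_j,\qquad x\in\R^2,
\]
where $\om_1,\om_2,\om_3$ are unit vectors at mutual angles $2\pi/3$. On $\Gamma$, the principal part of \eqref{eq} at $u_0$ is then
\begin{equation}\label{G0}
G_0^{\mu\nu}\p_\mu\p_\nu=\Box+g_\Gamma^{ab}(z)\p_{z_a}\p_{z_b},\qquad \Box=-\p_t^2+\Delta_x.
\end{equation}
For $\zeta=\sum\zeta_j\,dy_j$ we have $\langle\zeta,\zeta\rangle=-3(\zeta_1\zeta_2+\zeta_1\zeta_3+\zeta_2\zeta_3)$.

The incoming waves are three solutions of \eqref{eq} of the form
\begin{equation}\label{waves}
u_j=u_0+w_j,\qquad w_j=e_j(y)\frac{(y_j)_+^{k_j}}{k_j!},\qquad e_j\in C^\infty,
\end{equation}
where the $k_j$ are integers. Throughout the paper
\[
k=\min_j k_j\ge 4n+12,\qquad m=k-n,\qquad K=k_1+k_2+k_3.
\]

Near each point of the causal past $J^-(q)$, other than $q$, at most one $w_j$ is present. The superposition $u_0+\sum w_j$ is therefore an exact solution there.

\begin{definition}\label{inter}
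The interaction of the waves \eqref{waves} is a $C^2$ solution $u$ of \eqref{eq} near $q$ which equals $u_0+w_1+w_2+w_3$ in a neighborhood of $J^-(q)\setminus\{q\}$.
\end{definition}

The strength of the new wave is given by an algebraic quantity. For $p\in\Gamma$ consider the frozen equation
\begin{equation}\label{frozen}
g^{\mu\nu}(p,u_0(p)+U)\p_\mu\p_\nu U=F_2(p,u_0(p)+U)(\p U,\p U).
\end{equation}
Let $\epsilon_j$ be commuting parameters with $\epsilon_j^2=0$. If $\zeta_1\zeta_2\zeta_3\langle\zeta,\zeta\rangle\ne0$, then \eqref{frozen} has a unique formal solution
\begin{equation}\label{formal}
U=\sum_{\emptyset\ne I\subset\{1,2,3\}}U_I(\zeta)\prod_{j\in I}\epsilon_je^{\zeta_jy_j},\qquad U_j=e_j(p).
\end{equation}
One finds $U_{ij}$ by dividing by $s_{ij}:=-3\zeta_i\zeta_j$, and $U_{123}$ by dividing by $\langle\zeta,\zeta\rangle$. We call
\[
\cA_p(\zeta)=\langle\zeta,\zeta\rangle\,U_{123}(\zeta)
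\]
the \emph{amplitude}. It is a Laurent polynomial in $\zeta$, homogeneous of degree two, and it is trilinear in the $e_j(p)$.

We give three examples. First, consider $g^{\mu\nu}(y,u,\p u)\p_\mu\p_\nu u=f(y,u,\p u)$ with arbitrary smooth $f$. Differentiating once gives a system of the form \eqref{eq} for $(u,\p u)$, and lowers each $k_j$ by one. Our results thus apply to potential flow and to timelike minimal surfaces.

The second example is the Westervelt equation $\Box u=\beta\p_t^2(u^2)$ in $\R^{1+2}$, with $u_0=0$. Here $U_{ij}=2\beta(\zeta_i+\zeta_j)^2e_ie_j/s_{ij}$. On the cone $\langle\zeta,\zeta\rangle=0$ we have $\sum_{i<j}(\zeta_i+\zeta_j)^2/(\zeta_i\zeta_j)=3$, and so
\[
\cA(\zeta)=-4\beta^2(\zeta_1+\zeta_2+\zeta_3)^2e_1e_2e_3 .
\]

The third example is the Einstein vacuum system in dimension $n=4$. In wave coordinates it takes the form \eqref{eq}, with $u$ the matrix of the metric. We say that \eqref{waves} are \emph{gravitational waves} if $u_0$ and the $u_j$ are vacuum metrics which satisfy the wave coordinate condition. Let $z$ be arclength on $\Gamma$. For a symmetric tensor $e$ at $p\in\Gamma$ and a unit vector $\om\in\R^2$, put
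\[
\kappa(e,\om)=e(\p_z,\p_z)+i\,e(\p_z,\om^\perp\cdot\p_x),\qquad \kappa_j=\kappa(e_j(p),\om_j).
\]
The real and imaginary parts of $\kappa_j$ are the two polarizations of the $j$th wave. Its curvature has a jump of order $k_j-2$ at $p$ exactly when $\kappa_j\ne0$.

Plane waves realize every value of $\kappa_j$. Let $v=t+x\cdot\om_j$ and $X=(x\cdot\om_j^\perp,z)$, and take
\[
-dy_j\,dv+b(y_j)^2\gamma_{AB}(y_j)\,dX^AdX^B,\qquad \gamma=\exp\big(e\,(y_j)_+^{k_j}/k_j!\big),
\]
with $e$ symmetric and trace free. This metric is vacuum if $b''=-\frac18\operatorname{tr}(\gamma^{-1}\gamma')^2\,b$, and we take $b=1$ for $y_j\le0$. The functions $y_j$, $v/b$ and $X^A$ are wave coordinates.

\section{Statements of the Main Results}

Let $\Sigma_j$ be the characteristic hypersurface of $g(y,u)$ which continues $\{y_j=0\}$ from the past. Let $\cK$ be the causal future of $\Gamma$ for this metric, and let $\cQ=\p\cK$. The cone $\cQ$ is ruled by the null geodesics which leave $(0,z)\in\Gamma$ with velocity $(1,\om,0)$, where $\om=\om(\theta)=(\cos\theta,\sin\theta)$. We denote their affine parameter by $r$. Those with $\om=\om_j$ form a set $\ell_j\subset\Sigma_j$. For $\{i,j,c\}=\{1,2,3\}$, let $\cQ_c$ be the open sector of $\cQ$ between $\ell_i$ and $\ell_j$.

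Our first result locates the singularities.

\begin{theorem}\label{T1}
The interaction $u$ exists, its germ at $q$ is unique, and it is of class $C^m$. In a neighborhood of $q$ it has the following properties.
\begin{enumerate}[1.]
\item The fronts divide the complement of $\cK$ into ten regions. On the closure of each, $u$ is the restriction of a smooth function.
\item $u$ is smooth in the interior of $\cK$.
\item Each $\cQ_c$ is a smooth hypersurface, and $u$ is conormal to it: the derivatives of $u$ along any number of smooth vector fields tangent to $\cQ_c$ are locally bounded near $\cQ_c$.
\end{enumerate}
In particular, $\operatorname{sing\,supp}u\subset\Sigma_1\cup\Sigma_2\cup\Sigma_3\cup\cQ$.
\end{theorem}

Let $V_c$ be a smooth function near $q$ which equals $u$ in the exterior region adjacent to $\cQ_c$. Its Taylor series at the points of $\Gamma$ are determined by $u$. In Section \ref{transport} we construct a smooth defining function $s$ of $\cQ_c$ which is positive inside $\cK$ and satisfies $ds\to dt-\om\cdot dx$ as $r\to0$.

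\begin{theorem}\label{T2}
Let $\Gamma'\subset\Gamma$ be open, and let $d\ge K$ be an integer such that $V_i-V_j=O(|y'|^d)$ near $\Gamma'$ for all $i,j$. Then, near the generators of $\cQ_c$ which start on $\Gamma'$,
\begin{equation}\label{exp}
u=V_c+r^{-1/2}M(r,\theta,z)^{-1}a(\theta,z)\,s_+^{d+1/2}+O\big(s_+^{d+1/2+\delta}\big).
\end{equation}
Here $\delta>0$, the function $a$ is smooth, and $M$ is a smooth invertible matrix which is the identity at $r=0$. The remainder keeps its bound when differentiated along vector fields tangent to $\cQ_c$. Moreover:
\begin{enumerate}[1.]
\item If the Taylor polynomials of degree $d$ of $V_1,V_2,V_3$ at $(0,z)$ are not all equal, then $a(\cdot,z)$ has only finitely many zeros.
\item If the hypothesis holds for every $d$, then $u$ is smooth near these generators.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T3}
The hypothesis of Theorem \ref{T2} holds with $d=K$ and $\Gamma'=\Gamma$. In this case, with $p=(0,z)$,
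\begin{equation}\label{amp}
a(\theta,z)=-c_K\,\frac{\cA_p(\zeta)}{\zeta_1^{k_1+1}\zeta_2^{k_2+1}\zeta_3^{k_3+1}},\qquad \zeta_j=\frac{1+2\,\om(\theta)\cdot\om_j}{3},
\end{equation}
where $c_K^{-1}=3\sqrt6\,\pi\prod_{i=0}^K(i+\frac12)$.
\end{theorem}

We make some remarks about these statements.
\begin{enumerate}[1.]
\item The covector in \eqref{amp} is $\zeta=dt-\om\cdot dx$. It is null, and none of its components $\zeta_j$ vanishes on $\cQ_c$.
\item For the Westervelt equation with $\beta e_1e_2e_3\ne0$, every generator of every $\cQ_c$ is singular. Since the exponent is a half-integer, the solution is no longer piecewise smooth.
\item Theorem \ref{T2} applies to semilinear equations. For piecewise smooth waves it gives a necessary and sufficient condition for a new singularity, including in the case $\p_u^3f=0$ which is left open in \cite{SB2}.
\item We do not treat general conormal profiles, and we do not describe the singularity along the $\ell_j$. The lower bound on $k$ has not been optimized.
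\end{enumerate}

Our last result concerns general relativity.

\begin{theorem}\label{T4}
The interaction of three gravitational waves is a vacuum metric, and for $\zeta$ as in \eqref{amp},
\begin{equation}\label{grav}
\kappa(\cA_p(\zeta),\om)=-\frac{s_{12}^4\,\kappa_1\kappa_2\bar\kappa_3+s_{13}^4\,\kappa_1\bar\kappa_2\kappa_3+s_{23}^4\,\bar\kappa_1\kappa_2\kappa_3}{4\,s_{12}s_{13}s_{23}} .
\end{equation}
Suppose that $\kappa_1\kappa_2\kappa_3\ne0$ at $p$. Along the generators of $\cQ_1\cup\cQ_2\cup\cQ_3$ which start at $p$, with at most four exceptions,
\[
\operatorname{Riem}(u)=\operatorname{Riem}(V_c)+\mathcal R\,s_+^{K-3/2}+O\big(s_+^{K-3/2+\delta}\big),
\]
with $\mathcal R$ nowhere zero. The metric is not smooth there in any coordinates. If the $\kappa_j$ are real, there are no exceptions.
\end{theorem}

The right side of \eqref{grav} has the form of the tree-level amplitude for four gravitons, which goes back to DeWitt \cite{DW}. We derive it directly.

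\section{Outline of the Proofs}

A wave of the form \eqref{waves} does not affect the region ahead of its front. Each front is therefore determined by a part of the solution which has already been constructed. We use this to prove three claims.

\noindent{\bf Claim 1:} Outside $\cK$, the solution is obtained from finitely many smooth characteristic initial value problems. We solve them with a theorem of Rendall \cite{Re}. This fixes $\cQ$ before anything is known inside it.

\noindent{\bf Claim 2:} Inside $\cK$, the solution is regular under the radial vector field, and under the vector fields tangent to $\cQ$ which vanish near the $\ell_j$. We straighten $\cQ$ using only the exterior solution, so the change of variables causes no loss of derivatives. The commutators are controlled by a degenerate elliptic estimate on the sections of the cone. Blowing up the vertex is due to Melrose and Ritter \cite{MR}, and the use of the radial field with ellipticity inside the cone is found in the work of Beals \cite{Be1}.

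\noindent{\bf Claim 3:} After dilation about a point of $\Gamma$, the function $u-V_c$ converges to an explicit homogeneous free wave. Claim 2 allows us to transport the singularity of this limit along the generators, as one does for Friedlander's radiation field \cite{Fr}.

These claims are proved in Sections \ref{ext}, \ref{int} and \ref{lead}. Section \ref{ein} treats the Einstein equations, and the Appendix contains two inequalities.

\section{The Solution Outside the Cone}\label{ext}

Besides local existence and energy estimates for the Cauchy problem \cite[Chapter 6]{Ho}, we use two known facts.

\smallskip
\noindent{\bf (U)} \emph{Let $u,u'$ be $C^2$ solutions of \eqref{eq} in a closed region. Suppose that each past directed causal curve of $g(y,u)$ stays in the region until it meets either a spacelike face on which the Cauchy data agree, or a characteristic face on which $u=u'$. Then $u=u'$ in the region.}

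\smallskip
\noindent This is the energy inequality for the linear system satisfied by $u-u'$.

\smallskip
\noindent{\bf (R)} (Rendall \cite{Re}) \emph{Let $C$ be a smooth function. Let $H,H'$ be smooth hypersurfaces which are characteristic for $g(y,C)$ and meet transversally at $q$. There is a smooth function near $q$ which solves \eqref{eq} in the closed quadrant to the future of $H$ and $H'$, and equals $C$ on its boundary.}

\smallskip
\noindent Rendall's proof does not depend on the dimension. Transport equations determine all derivatives on the two faces, and Whitney's extension theorem reduces the problem to a Cauchy problem.

We shall apply (R) to two smooth pieces of characteristic hypersurfaces, swept out by the future generators from a common edge. The edge may have a boundary, and the data are smooth on each piece and continuous across the edge. In this situation we extend the data to a smooth function $C$, extend the edge past its boundary, and take the two null hypersurfaces of $g(y,C)$ through the extended edge. They contain the given pieces, because a characteristic hypersurface is ruled by null geodesics.

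\subsection{The fronts}
For $I\subset\{1,2,3\}$, let $u_I$ be the solution with the Cauchy data of $u_0+\sum_{j\in I}w_j$ on $t=-t_0$. Near $q$ these data are bounded in $H^k\times H^{k-1}$, uniformly in $t_0$. Thus, for small $t_0>0$, the $u_I$ exist in a fixed neighborhood of $q$ and are of class $C^m$. We have $u_{\{j\}}=u_j$, and we put $u=u_{123}$.

Solve the eikonal equation of $g(y,u_I)$ with $\phi_j=y_j$ on $t=-t_0$ and $\p_t\phi_j>0$. We call $\{\phi_j=0\}$ the $j$th front of $u_I$. Since $\{\phi_j\le0\}$ is a past set, (U) gives
\begin{equation}\label{past}
u_I=u_{I\setminus J}\quad\text{on}\quad\{\phi_j\le0\text{ for all }j\in J\},
\end{equation}
and the fronts of the two solutions agree in this set. Also by (U), $u_I=u_0$ on $\{y_1,y_2,y_3\le0\}$. The generators of $\{y_j=0\}$ in this set therefore lie in the $j$th front. In particular, this front contains $\Gamma$ and is tangent to $\{y_j=0\}$ there.

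At a point of $J^-(q)\setminus\{q\}$ at least two of the $y_j$ are negative, and so are the corresponding $\phi_j$. By \eqref{past}, $u$ satisfies Definition \ref{inter}. The uniqueness of the germ follows from (U).

\subsection{Two waves}\label{two}
The superposition $u_0+w_i+w_j$ is an exact solution in the past set $\{y_i+y_j\le0\}$, so it equals $u_{ij}$ there. The two fronts of $u_{ij}$ meet along $\{y_i=y_j=0\}$, and they divide a neighborhood of $q$ into four quadrants. In three of these, $u_{ij}$ equals $u_0$, $u_i$ or $u_j$, and it is smooth up to the boundary.

The faces of the fourth quadrant are swept out by null geodesics of $g(y,u_i)$ and $g(y,u_j)$. These issue from the edge into the sides where the metrics are smooth. So the faces, and the values of $u_{ij}$ on them, are smooth. By (R) and (U), $u_{ij}$ is smooth on the closed fourth quadrant too.

\subsection{Three waves}
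Now let $\phi_j$ refer to $u$. By \eqref{past}, $u$ is the restriction of a smooth function on each closed orthant of $(\phi_1,\phi_2,\phi_3)$, except possibly the positive one.

Fix $\{i,j,c\}=\{1,2,3\}$. The half edge $E_c=\{\phi_i=\phi_j=0,\ \phi_c\ge0\}$ lies in the transversal intersection of a smooth face of $u_{ic}$ with a smooth face of $u_{jc}$. Hence it is smooth, with boundary $\Gamma$. The future generators of $\Sigma_i$ from $E_c$ lie in the orthant $\{\phi_i\le0,\ \phi_j,\phi_c\ge0\}$, where the metric is smooth. They sweep out a smooth piece $H_i$ of $\Sigma_i$ which is bounded by $E_c$ and $\ell_i$, and $u$ is smooth on $H_i$. We define $H_j$ in the same way.

By (R) there is a smooth function $V_c$ which solves \eqref{eq} in a quadrant whose faces contain $H_i$ and $H_j$, and which equals $u$ on $H_i\cup H_j$. From now on we use this choice of $V_c$, and we write $g_c=g(y,V_c)$. The quadrant is a future set containing $\Gamma$, so
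\begin{equation}\label{Vsol}
\cP(V_c)=0\quad\text{in the causal future of $\Gamma$ for $g_c$}.
\end{equation}

Cut the light cone of $g_c$ over $\Gamma$ by a plane on which $t$ and $z$ are constant, and dilate the section by $1/t$. As $t\to0$, the section converges smoothly to the unit circle, and the faces of the quadrant converge to its tangents at $\om_i$ and $\om_j$. The faces are tangent to the cone along $\ell_i$ and $\ell_j$, since they share these generators with it. Thus $H_i$, $H_j$ and one sector of the cone bound a closed region $R_c$ whose sections are curvilinear triangles.

A past directed causal curve of $g_c$ which starts in $R_c$ cannot enter the interior of the cone, so it leaves $R_c$ through $H_i\cup H_j$. By (U), $u=V_c$ on $R_c$. The sector is then ruled by null geodesics of $g(y,u)$, and so it is $\cQ_c$. The seven orthants and $R_1,R_2,R_3$ cover the complement of $\cK$. This proves part 1 of Theorem \ref{T1} and the smoothness of $\cQ_c$.

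Since $u\in C^m$ and $\ell_c\subset R_i\cap R_j$, we also obtain
\begin{equation}\label{match}
\p^\beta(V_i-V_j)=0\quad\text{on }\ell_c,\qquad|\beta|\le m.
\end{equation}
In particular, $V_i-V_j=O(|y'|^{m+1})$.

\section{Spaces of Functions on the Cone and Conormal Regularity}\label{int}

\subsection{Straightening the cone}
On the model cone $\cK_0=\{|x|\le t\}$ we use the coordinates $(t,\xi,z)$, where $\xi=x/t$ lies in the closed unit disc $\overline{\mathbb D}$. We put
\[
\rho=1-|\xi|^2,\qquad S=t\p_t+x\cdot\p_x,\qquad \p_\theta=\xi_1\p_{\xi_2}-\xi_2\p_{\xi_1}.
\]
The symbol $\p$ always stands for the derivatives in $(t,x,z)$. Note that $t\rho$ is comparable to the distance to $\p\cK_0$.

\begin{definition}
The space $\cC^l$ consists of the functions of $(t,\xi,z)\in[0,T]\times\overline{\mathbb D}\times\{|z|\le T\}$ which are smooth where $\xi\notin\{\om_1,\om_2,\om_3\}$, and all of whose derivatives in $(t,z)$ are of class $C^l$.
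\end{definition}

These spaces are closed under composition with smooth functions. Moreover, $\p$ maps $t^d\cC^l$ to $t^{d-1}\cC^{l-1}$, and $t^d\cC^l\subset C^l(\cK_0)$ when $d>l$.

Choose a smooth partition of unity $\chi_1,\chi_2,\chi_3$ on $\overline{\mathbb D}\setminus\{\om_1,\om_2,\om_3\}$ with the following properties. The function $\chi_c$ equals $1$ near the open arc between $\om_i$ and $\om_j$, which we call arc $c$. It vanishes near $\om_c$. Near each $\om_j$ the partition depends only on the polar angle about $\om_j$.

Let $\Phi_c(y',z)=\exp_{(0,z)}(y',0)$ be the normal exponential map of $\Gamma$ for $g_c$. On $\cK_0$ we define
\[
\Phi=\sum_c\chi_c\Phi_c,\qquad \tilde u=\sum_c\chi_c\,V_c\circ\Phi_c,\qquad v=u\circ\Phi-\tilde u .
\]

\begin{lemma}\label{straight}
Suppose that $V_i-V_j=O(|y'|^d)$ with $d\ge m+1$. Then
\begin{equation}\label{glue}
\Phi-\Phi_c\in t^{d+1}\cC^{m-1},\qquad \tilde u-V_c\circ\Phi_c\in t^d\cC^{m-1},
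\end{equation}
and near $q$ the map $\Phi$ is a $C^{m-1}$ diffeomorphism of $\cK_0$ onto $\cK$. The extension of $v$ by zero is of class $C^{m-1}$, and
\begin{equation}\label{veq}
G^{\mu\nu}(y,v)\p_\mu\p_\nu v=B(y,v,\p v)+f(y),
\end{equation}
where:
\begin{enumerate}[(a)]
\item $G$ and $B$ are smooth functions of $(v,\p v)$ with values in $\cC^{m-3}\cap C^{m-3}(\cK_0)$, and $B(y,0,0)=0$.
\item $G(y,0)=G_0$ on $\Gamma$. On $\p\cK_0$, $G(y,0)$ maps the conormal to a multiple of $S$.
\item $f+\Box(\tilde u-V_c\circ\Phi_c)\in t^{d-1}\cC^{m-3}$, and the extension of $f$ by zero is of class $C^{m-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Christoffel symbols of $g_i$ and $g_j$ differ by $O(|y'|^{d-1})$. By \eqref{match}, they agree on $\ell_c$ with their derivatives up to order $m-1$. Hence $\Phi_i-\Phi_j=O(|y'|^{d+1})$, and its derivatives up to order $m-1$ vanish where $\xi=\om_c$. It follows that
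\[
t^{-d-1}(\Phi_i-\Phi_j)\quad\text{and}\quad t^{-d}(V_i\circ\Phi_i-V_j\circ\Phi_j)
\]
are smooth in $(t,\xi,z)$ and are $O(|\xi-\om_c|^m)$. Near $\om_c$ we have $\Phi=\Phi_i+\chi_j(\Phi_j-\Phi_i)$ and $|\p_\xi^\beta\chi_j|\le C|\xi-\om_c|^{-|\beta|}$. The same formula holds for $\tilde u$. This proves \eqref{glue}.

The map $\Phi$ is $C^1$-close to the identity, and it sends the rays of $\p\cK_0$ to the generators of $\cQ$. So it is a diffeomorphism onto $\cK$. Near arc $c$ we have $\Phi=\Phi_c$ and $v=(u-V_c)\circ\Phi_c$. Thus the derivatives of $v$ up to order $m-1$ vanish on the open arcs, and by continuity on all of $\p\cK_0$.

Write \eqref{eq} in the coordinates given by $\Phi$, and substitute $u\circ\Phi=\tilde u+v$. This gives \eqref{veq} with $f=-\cP(\tilde u\circ\Phi^{-1})\circ\Phi$. The coefficients involve two derivatives of $\Phi$ and $\tilde u$, so (a) follows from \eqref{glue}. On $\Gamma$ we have $D\Phi=\operatorname{Id}$ and $\tilde u=u_0$. Near arc $c$, $G(y,0)$ is the pullback of $g_c^{-1}$ by $\Phi_c$. These two facts and continuity give (b).

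By \eqref{Vsol}, $\cP(V_c)\circ\Phi_c=0$ in $\cK_0$. Subtracting this from $-f$ and using \eqref{glue} and \eqref{G0} gives the first part of (c). It also shows that $f=0$ near the open arcs, which gives the second part.
\end{proof}

\subsection{The main estimate}
Fix finitely many smooth vector fields $\Omega$ on $\overline{\mathbb D}$ which are tangent to the circle and vanish near $\om_1,\om_2,\om_3$. They commute with $S$ and $\p_z$. We write $Z^\alpha$ for a word of length $|\alpha|$ in the letters $S$, $\p_z$ and $\Omega$, and $\#\alpha$ for the number of letters $\Omega$ in it. All these vector fields preserve $\cC^l$.

\begin{prop}\label{main}
For every word, $|Z^\alpha v|\le C_\alpha(t\rho)^2$. This holds in a neighborhood of $q$ which depends neither on $\alpha$ nor on the fields $\Omega$.
\end{prop}

At an interior point of $\cK_0$ the fields can be chosen to span all directions. At a point over an open arc they can be chosen to generate all vector fields tangent to $\p\cK_0$. Since $\Phi$ and $\tilde u$ are smooth at such points, the proposition implies parts 2 and 3 of Theorem \ref{T1}.

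\begin{proof}
{\bf Step 1: Regularization.} With a cutoff in $z$, interpolate between $G$ and the constant matrix $G_0(q)$, and multiply $B$ and $f$ by the same cutoff. Properties (a) and (b) are preserved, with a new $g_\Gamma$, and the coefficients are now defined for all $z$. Extend $G$ and $B$ outside $\cK_0$ as $C^{m-3}$ functions, keeping $B(y,0,0)=0$.

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $f_\eps=\vartheta(t\rho/\eps)f$. By (c), the functions $f_\eps$ are bounded in $C^{m-3}$, and each $Z^\alpha f_\eps$ is bounded uniformly in $\eps$. Solve \eqref{veq} with source $f_\eps$ and zero data at $t=0$. The solutions $v_\eps$ exist on a fixed interval $[0,T]$ and have supports in a fixed compact set. They are bounded in $H^{m-3}$, and therefore in $C^{R+2}$, where $R=2n+6$.

We can regard \eqref{veq} as a linear equation for $v_\eps$ with principal part $G(y,0)$. So $v_\eps$ is supported in the causal future of $\operatorname{supp}f_\eps$ for this metric. By (b), this set is closed and lies in the interior of $\cK_0$. The coefficients are smooth there, and hence $v_\eps$ is smooth.

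A subsequence of $v_\eps$ converges in $C^2$, and by local uniqueness the limit equals $v$ near $q$. It suffices to prove the estimate for $v_\eps$, uniformly in $\eps$, on $[0,T']$ for each $T'<T$. We drop the subscript $\eps$. Below, $\|\cdot\|$ is the norm of $L^2(dx\,dz)$ at time $t$, and $w$ is a smooth function supported in the interior of $\cK_0$. The inequalities of Hardy and Poincar\'e on the disc give
\begin{equation}\label{hardy}
t^{-1}\|w\|\le\|w/(t\rho)\|\le C\|\p w\|,\qquad \sup|w/(t\rho)|\le C\sup|\p w|.
\end{equation}

{\bf Step 2: The structure of the operator.} Let $L=G^{\mu\nu}(y,v)\p_\mu\p_\nu$, and define the list of derivatives
\[
\cD w=\big(t\rho\,\p_x^2w,\ \ t^{-1}\p_\theta^2w,\ \ \p Sw,\ \ \p\p_zw,\ \ \p w\big).
\]
We claim that
\begin{equation}\label{struct}
L=\Box+A\cdot\cD,\qquad A=A_0(y)+\frac{v}{t\rho}\,A_1(y,v),
\end{equation}
where $A_0\in\cC^0$, and $A_1$ is a smooth function of $v$ with values in $\cC^0$.

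By (b), $G(y,0)-G_0\in t\,\cC^{m-3}$. Substitute $t\p_t=S-t\xi\cdot\p_x$ in the corresponding operator. We obtain terms in $\p S$, $\p\p_z$ and $\p$, and a term $t\,b^{ij}\p_{x_i}\p_{x_j}$, where
\[
b^{ij}=t\,(G(y,0)-G_0)(d\xi_i,d\xi_j)\in\cC^{m-3}.
\]
On the circle, both $G(y,0)$ and $G_0$ map $d\rho$ to a multiple of $S$, and $S\xi=0$. So $\xi_ib^{ij}=0$ there. It follows that $b=\rho\,b'+b''\,\xi^\perp\otimes\xi^\perp$ with $b',b''\in\cC^0$, and this term is a combination of the entries of $\cD$. The same substitution shows that $t\rho\,\p^2$ is such a combination. This accounts for $G(y,v)-G(y,0)$ and proves \eqref{struct}.

A direct computation gives
\begin{equation}\label{sim}
t^2\Box=\rho\Delta_\xi+\p_\theta^2+(2\xi\cdot\p_\xi-S+1)S-\xi\cdot\p_\xi .
\end{equation}
By Lemma \ref{ell},
\[
\|\cD w\|\le C\big(t\|\Box w\|+\|\p Sw\|+\|\p\p_zw\|+\|\p w\|\big).
\]
The coefficient $A$ is bounded, by \eqref{hardy}. If $T$ is small we can therefore use \eqref{struct} and absorb the error, which gives
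\begin{equation}\label{Dw}
\|\cD w\|\le C\big(t\|Lw\|+\|\p Sw\|+\|\p\p_zw\|+\|\p w\|\big).
\end{equation}
This is the last restriction on $T$, and it does not involve $\alpha$ or $\Omega$.

{\bf Step 3: Commutators.} Each $\Omega$ has the form $b(\xi)\p_\theta+\rho\,b'(\xi)\cdot\p_\xi$ with smooth $b,b'$. It follows that the commutator of any letter with $\cD$ is a combination of the entries of $\cD$, with coefficients smooth in $\xi$. By \eqref{sim},
\[
(S+2)\Box=\Box S,\qquad[\p_z,\Box]=0,\qquad[\Omega,\Box]=t^{-1}b_\Omega(\xi)\cdot\cD .
\]
Apply to \eqref{veq} the word $Z^\alpha$, with $S$ replaced by $S+2$. If $|\alpha|=l$, we find that
\begin{equation}\label{comm}
|LZ^\alpha v|\le C\Big(t^{-1}\sum_{\substack{|\beta|<l\\ \#\beta<\#\alpha}}|\cD Z^\beta v|
+\sum_{\substack{|\beta|<l\\|\beta|+|\gamma|\le l}}|Z^\gamma A|\,|\cD Z^\beta v|
+\sum_{|\gamma|\le l}|Z^\gamma(B+f)|\Big).
\end{equation}
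The singular factor $t^{-1}$ multiplies only words with fewer letters $\Omega$. We shall prove by induction on $l$ that
\begin{equation}\label{Hl}
\|\p Z^\alpha v\|\le Ct^2,\qquad\|LZ^\alpha v\|\le Ct,\qquad|\alpha|\le l.
\end{equation}

{\bf Step 4: Pointwise bounds.} Assume \eqref{Hl} for words of length less than $l$. We claim that
\begin{equation}\label{Linf}
|\p^\beta Z^\gamma v|\le C\qquad\text{for }|\beta|\le2,\quad|\gamma|\le l/2.
\end{equation}
Let $v_\la(y',z)$ be $v(\la y',z)$ multiplied by a fixed cutoff in $t$ which is supported near $t=1$. The letters are invariant under this dilation, and they are smooth on the support of $v_\la$.

Since $v$ is bounded in $C^{R+2}$ and vanishes for $t\le0$, we have $\|v_\la\|_{H^R}\le C\la^2$. By \eqref{Hl} and \eqref{hardy}, $\|Z^\alpha v_\la\|_{L^2(\R^n)}\le C\la^2$ for $|\alpha|\le l-1$. If $l\ge4$, then $l/2\le\frac23(l-1)$, and Lemma \ref{interp} gives
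\[
\|Z^\gamma v_\la\|_{H^{R/3}}\le C\la^2,\qquad|\gamma|\le l/2.
\]
If $l\le3$, this follows directly from the bound in $H^R$. As $R/3>n/2+2$, the Sobolev inequality gives $\|Z^\gamma v_\la\|_{C^2}\le C\la^2$. Undoing the dilation proves \eqref{Linf}. The cutoff costs an arbitrarily small loss in $T'$.

{\bf Step 5: The induction.} Expand the last two sums in \eqref{comm} by the chain rule, recalling that $B(y,0,0)=0$. Apart from $Z^\gamma f$, we obtain bounded multiples of nonempty products of the factors
\[
\frac{Z^\gamma v}{t\rho},\qquad \p Z^\gamma v,\qquad \cD Z^\beta v\quad(|\beta|<l),
\]
with at most $l$ letters in all. Every factor but one has at most $l/2$ letters, and is bounded by \eqref{Linf} and \eqref{hardy}. We estimate the remaining factor in $L^2$, using \eqref{hardy} again. Also $\|Z^\gamma f\|\le Ct$, because the section of the cone has area $\pi t^2$.

Put $E_j(t)=\sum_{|\alpha|=l,\,\#\alpha=j}\|\p Z^\alpha v\|$. By \eqref{Dw} and the induction hypothesis,
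\[
\|\cD Z^\beta v\|\le C\Big(t^2+\sum_{i\le\#\beta}E_i\Big),\qquad|\beta|<l.
\]
Thus \eqref{comm} gives, for $|\alpha|=l$,
\begin{equation}\label{LZ}
\|LZ^\alpha v\|\le C\Big(t+\sum_iE_i+t^{-1}\sum_{i<\#\alpha}E_i\Big).
\end{equation}
The coefficients of $L$ are uniformly Lipschitz, so the energy inequality $\|\p w(t)\|\le C\int_0^t\|Lw\|$ holds. Let $\mu_j(t)=\sup_{\tau\le t}\tau^{-2}E_j(\tau)$, which is finite because $v$ vanishes for small $t$. Then
\[
\mu_j(t)\le C\Big(1+\int_0^t\sum_i\mu_i\,d\tau+\sum_{i<j}\mu_i(t)\Big).
\]
Induction on $j$ removes the last sum, and Gronwall's inequality bounds all the $\mu_j$. Together with \eqref{LZ}, this proves \eqref{Hl}. The same argument, with empty sums, covers $l=0$.

Hence \eqref{Linf} holds for every word. Integrating twice from $\p\cK_0$ proves the proposition, and completes the proof of Theorem \ref{T1}.
\end{proof}

\section{The Proofs of Theorems \ref{T2} and \ref{T3}}\label{lead}

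\subsection{Dilations}
For $p\in\Gamma$ and a function $w$, write $w^\la(y)=w(p+\la y)$. All estimates below are locally uniform in $p$.

\begin{lemma}\label{scale}
Let $L$ be a second order linear system with $C^l$ coefficients, $l\ge n+2$, whose principal part is scalar and equals \eqref{G0} on $\Gamma$. Let $t'$ be $t$ or $y_i+y_j$. Suppose that $Lw=f$, that $w=0$ for $t'<0$, and that
\[
\la^{2-d}f^\la=f_p(y')+O(\la)\quad\text{in }C^l_{\rm loc}.
\]
Then $\la^{-d}w^\la=W_p(y')+O(\la)$ in $C^{l-n}_{\rm loc}$. Here $W_p$ is the solution of $\Box W_p=f_p$ which vanishes for $t'<0$, and it is homogeneous of degree $d$.
\end{lemma}

\begin{proof}
The coefficients of the dilated operator differ from those of \eqref{G0}, frozen at $p$, by $O(\la)$ in $C^l_{\rm loc}$. The covector $dt'$ is timelike. Energy estimates on bounded lens-shaped domains show that $\la^{-d}w^\la$ is bounded in $H^{l+1}_{\rm loc}$. The frozen operator applied to $\la^{-d}w^\la-W_p$ is then $O(\la)$ in $H^{l-1}_{\rm loc}$. So this difference is $O(\la)$ in $H^l_{\rm loc}\subset C^{l-n}_{\rm loc}$. The limit of a family of dilations is homogeneous.
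\end{proof}

\subsection{The homogeneous wave}
Assume the hypothesis of Theorem \ref{T2}, fix $c$, and let $p\in\Gamma'$. Let $P_i(y')$ be the Taylor polynomial of degree $d$ of $V_i-V_c$ at $p$. It is homogeneous. Since the $V_i$ solve \eqref{eq} to infinite order on $\Gamma$, it satisfies $\Box P_i=0$.

The statements \eqref{glue} and (c) are local in $z$, so they hold over $\Gamma'$ with this $d$. We regard \eqref{veq} as a linear equation for $v$, and apply Lemma \ref{scale} with $l=m-3$. By (c), the limiting source is $-\Box\sum\chi_iP_i$ in $\cK_0$. Therefore
\begin{equation}\label{vlim}
\la^{-d}v^\la=H-\sum_i\chi_iP_i+O(\la)\quad\text{in }C^2_{\rm loc}(\cK_0).
\end{equation}
Here $H(t,x)$ is homogeneous of degree $d$, solves $\Box H=0$ in $\cK_0$, and equals $P_i$ over arc $i$. Write its boundary value as $t^d\beta(\theta)$, so that $\beta=0$ on arc $c$.

Let $\sigma=t^2-|x|^2$, and let $E=(2\pi)^{-1}\sigma^{-1/2}1_{\cK_0}$ be the forward fundamental solution of $-\Box$. By homogeneity,
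\[
-\Box(1_{\cK_0}H)=(2d+1)|x|^{d-1}\beta(\theta)\,\delta(t-|x|).
\]
Convolve with $E$. The integral along the generator with direction $\om'=\om(\theta')$ is
\[
\int_0^\infty\tau^d\big(\sigma-2\tau(t-x\cdot\om')\big)_+^{-1/2}\,d\tau,
\]
which is a beta integral. We obtain, with a constant $C_d>0$,
\begin{equation}\label{poisson}
H(t,x)=C_d\,\sigma^{d+1/2}\int_0^{2\pi}\frac{\beta(\theta')\,d\theta'}{(t-x\cdot\om(\theta'))^{d+1}} .
\end{equation}
The integral is smooth up to arc $c$. So for $\theta$ in this arc and small $s/r$,
\begin{equation}\label{Has}
H(s+r,r\om(\theta))=r^{-1/2}s^{d+1/2}\big(a(\theta,z)+(s/r)\,b(s/r,\theta,z)\big),
\end{equation}
where $b$ is smooth and
\[
a(\theta,z)=2^{d+1/2}C_d\int_0^{2\pi}\frac{\beta(\theta')\,d\theta'}{(1-\cos(\theta-\theta'))^{d+1}} .
\]

We now prove statement 1 of Theorem \ref{T2} for this function $a$. Put $\varsigma=e^{i\theta}$. Then $a$ is a nonzero constant times
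\[
\varsigma^{d+1}\oint\frac{\pi(\varsigma')\,d\varsigma'}{(\varsigma'-\varsigma)^{2d+2}},\qquad \pi(e^{i\theta'})=e^{id\theta'}\beta(\theta').
\]
On each arc, $\pi$ is a polynomial of degree at most $2d$. Integrating by parts $2d+1$ times shows that the integral is a rational function of $\varsigma$. The coefficients of its principal part at $\om_j$ are nonzero multiples of the jumps of $\pi,\pi',\dots,\pi^{(2d)}$ there.

Suppose that $a$ has infinitely many zeros. Then all these jumps vanish, so $\pi$ is a single polynomial, and it is zero because it vanishes on arc $c$. Each $P_i$ then vanishes over an arc, and hence on the whole cone. Formula \eqref{poisson}, applied to $P_i$, gives $P_i=0$. This proves statement 1.

\subsection{Transport along the generators}\label{transport}
Let $\Gamma_s=\{t=s,\ x=0\}$. Parametrize its future null normals for $g_c$ smoothly as $N(s,\theta,z)$, with $g_c(N,\p_t)=-1$ and $N(0,\theta,z)=(1,\om(\theta),0)$. We use the coordinates
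\begin{equation}\label{bondi}
(s,r,\theta,z)\longmapsto\exp_{(s,0,z)}\big(rN(s,\theta,z)\big)=(s+r,r\om(\theta),z)+O\big((|s|+r)^2\big).
\end{equation}
Then $\cQ_c\subset\{s=0\}$. By the Gauss lemma, the gradient of $s$ is $-\p_r$. The frame $\p_s,\p_r,r^{-1}\p_\theta,\p_z$ is smooth and nondegenerate up to $r=0$. The linearization of $\cP$ at $V_c$ therefore has the form
\[
L_c=-2\Big(\p_r+\frac1{2r}+\mathcal B\Big)\p_s+r^{-2}\mathcal T .
\]
Here $\mathcal B$ is a matrix, $\mathcal T$ is a second order operator in $r\p_r,\p_\theta,\p_z$, and all coefficients are smooth in $(s,r,\theta,z)$.

Let $M(s,r,\theta,z)$ solve $\p_rM=M\mathcal B$, with $M=\operatorname{Id}$ at $r=0$. Put
\[
h=u-V_c,\qquad\psi=r^{1/2}M\p_sh .
\]
Then
\begin{equation}\label{tr}
2\p_r\psi=r^{1/2}M\big(r^{-2}\mathcal Th-L_ch\big).
\end{equation}
By \eqref{Vsol}, in $s\ge0$ the function $L_ch$ is a sum of products $h\,\p^2h$ and $\p^\beta h\,\p^\gamma h$, $|\beta|,|\gamma|\le1$, multiplied by smooth functions of $(y,h,\p h)$.

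Restrict $\theta$ to a compact part of arc $c$, $z$ to a compact part of $\Gamma'$, and $s$ to $0\le s\le\eps_0r$. If $\eps_0$ is small, then $\chi_c=1$ in this region, so $v=h\circ\Phi_c$. We write $w\in\cS^{b,\nu}$ if
\[
|X^\alpha w|\le C_\alpha\,r^b(s/r)^\nu
\]
for all words in the commuting fields $X=r\p_r,\ s\p_s,\ \p_\theta,\ \p_z$. Note that $\p$ maps $\cS^{b,\nu}$ to $\cS^{b-1,\nu-1}$.

By \eqref{bondi}, the coordinates $(r,s/r,\theta,z)$ and $(t,\xi,z)$ are related, through $\Phi_c$, by a diffeomorphism which is smooth up to the boundary. It matches $r=0$ with $t=0$, and $s=0$ with $\rho=0$. The fields $X$ are therefore smooth combinations of suitable letters $Z$, and Proposition \ref{main} gives $h\in\cS^{2,2}$.

By \eqref{vlim}, and because $v$ vanishes to second order on $\p\cK_0$, we also have $|h|\le Cr^d(s/r)^2$. Interpolate between these two bounds on unit boxes in $(\log r,\log s,\theta,z)$, using
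\begin{equation}\label{LK}
\|w\|_{C^j}\le C\|w\|_{C^0}^{1-j/l}\|w\|_{C^l}^{j/l}
\end{equation}
with $l$ large. We obtain $h\in\cS^{b,2}$, where $b=d-\eps$ and $\eps\in(0,\frac12)$ is arbitrary.

Suppose that $h\in\cS^{b,\nu}$ with $\nu\ge2$. Then $L_ch\in\cS^{2b-2,2\nu-2}\subset\cS^{b-2,\nu}$, and \eqref{tr} gives
\begin{equation}\label{drpsi}
\p_r\psi\in\cS^{b-3/2,\nu}.
\end{equation}
On the surface $r=s/\eps_0$ we have $X^\alpha\psi=O(s^{b-1/2})$. If $\nu<b-\frac12$, integrating in $r$ from this surface gives $\psi\in\cS^{b-1/2,\nu}$. Integrating in $s$ from $s=0$ then gives $h\in\cS^{b,\nu+1}$. After finitely many steps we reach $h\in\cS^{b,d}$. With $\nu=d$, \eqref{drpsi} implies
\begin{equation}\label{far}
\psi(s,r)-\psi(s,r_1)=O\big(s^dr_1^{-1/2-\eps}\big),\qquad r\ge r_1\ge s/\eps_0 .
\end{equation}

We take $r_1=s^{1-\gamma}$ with $\gamma=1/(2d+1)$. Apply \eqref{vlim} with $\la=r_1$ and $p=(0,z)$. Since $P_c=0$, it gives, together with \eqref{bondi},
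\[
\p_sh(s,r_1)=(\p_tH)(s+r_1,r_1\om)+O(r_1^d).
\]
Now $r_1^{d+1/2}=s^d$ and $s/r_1=s^\gamma$. So \eqref{Has} yields
\[
\psi(s,r_1)=(d+\tfrac12)\,a\,s^{d-1/2}+O\big(s^{d-1/2+\gamma}\big).
\]
The right side of \eqref{far} is $O(s^{d-1/2+\gamma/2-\eps})$. Choosing $\eps=\gamma/4$, we conclude that for $r$ bounded away from zero,
\[
\p_sh=(d+\tfrac12)\,r^{-1/2}M^{-1}a\,s^{d-1/2}+O\big(s^{d-1/2+\gamma/4}\big).
\]
Integrating in $s$ proves \eqref{exp}, with $M$ evaluated at $s=0$. All $X$ derivatives of the remainder are $O(s^d)$. By \eqref{LK} they are $O(s^{d+1/2+\delta})$ with $\delta=\gamma/8$.

If the hypothesis holds for every $d$, then all derivatives of $h$ vanish as $s\to0^+$. Since $h=0$ for $s\le0$, it is smooth. This completes the proof of Theorem \ref{T2}. \qed

\subsection{The proof of Theorem \ref{T3}}
Define $w_J$ by $u_I=\sum_{J\subset I}w_J$ for all $I$. This agrees with \eqref{waves} when $|J|=1$. Let
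\[
k_I=\sum_{j\in I}k_j,\qquad Y_I=\prod_{j\in I}\frac{(y_j)_+^{k_j}}{k_j!}.
\]

\begin{lemma}\label{mob}
For $I\ne\emptyset$, $\la^{-k_I}w_I^\la$ converges locally uniformly to a function $W_I(y')$. The limit $W=W_{123}$ vanishes for $t<0$ and satisfies
\[
\Box W=\cA_p(\p_{y_1},\p_{y_2},\p_{y_3})\,Y_{123},
\]
where $\p_{y_j}^{-1}$ denotes integration from $-\infty$.
\end{lemma}

\begin{proof}
Clearly $\la^{-k_j}w_j^\la=e_j(p)Y_j+O(\la)$ in $C^m_{\rm loc}$. By Section \ref{two}, $w_{ij}=0$ for $y_i+y_j<0$. A point near $q$ with $t<0$ satisfies $y_j\le-|y'|/C$ for some $j$, and so it lies ahead of the $j$th front of every $u_I$. By \eqref{past}, $w_{123}=0$ there.

For $|I|\ge2$ and $\tau\in[0,1]^I$, put $u(\tau)=\sum_{J\subsetneq I}\big(\prod_{j\in J}\tau_j\big)w_J$. At the vertex $(1,\dots,1)$ this equals $u_I-w_I$. At every other vertex it is one of the solutions $u_J$. Hence
\[
\cP(u_I)-\cP(u_I-w_I)=-\int_{[0,1]^I}\Big(\prod_{j\in I}\p_{\tau_j}\Big)\cP(u(\tau))\,d\tau .
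\]
The left side is a linear operator applied to $w_I$. It has principal part $g(y,u_I)$ and $C^{m-2}$ coefficients.

By the chain rule, the right side is a sum of products of functions $w_J$, $\emptyset\ne J\subsetneq I$, whose index sets cover $I$. The coefficients are $C^{m-2}$. The factors carry at most two derivatives in all, because $F$ is quadratic in $\p u$. After dilation and multiplication by $\la^{2-k_I}$, a product is $O(\la)$ if its index sets overlap or if it has fewer than two derivatives. The other products converge, at the rate $\la$, to the corresponding terms of \eqref{frozen}.

We apply Lemma \ref{scale} first for $|I|=2$, with $l=m-2$, and then for $|I|=3$, with $l=m-n-4$. It shows that the limits exist, and that $\sum_IW_I\prod_{j\in I}\epsilon_j$ solves \eqref{frozen}.

The operator $\p_{y_j}$ acts only on the $j$th factor of $Y_I$, just as it acts only on the $j$th exponential in \eqref{formal}. On functions of $(y_i,y_j)$ we have $\Box=-3\p_{y_i}\p_{y_j}$. So the equations for the $W_I$ are those for the $U_I$, with $\zeta_j$ replaced by $\p_{y_j}$. This gives $W_{ij}=U_{ij}(\p)Y_{ij}$ and the stated equation for $W$.
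\end{proof}

We have
\[
u-w_{123}=u_{12}+u_{13}+u_{23}-u_1-u_2-u_3+u_0.
\]
By Section \ref{two}, there is a smooth function $U^*$ which equals this sum near $\Gamma$ in every closed cone contained in $\{y_1,y_2,y_3>0\}\cup\Gamma$. The region $R_c$ contains an open set of such directions at each $p\in\Gamma$. There $V_c-U^*=w_{123}=O(|y'|^K)$. Thus the Taylor polynomial of $V_c-U^*$ of degree $K-1$ vanishes at every $p$. It follows that $V_i-V_j=O(|y'|^K)$.

Let $P$ be the Taylor polynomial of degree $K$ of $V_c-U^*$ at $p$. Since $u-V_c=w_{123}-(V_c-U^*)$, Lemma \ref{mob} and \eqref{vlim} give $H=W-P$ inside $\cK_0$ near arc $c$.

Choose a multi-index $\beta$ such that $\zeta^\beta\cA_p(\zeta)$ is a polynomial, and let $\alpha_j=k_j+1$. Then $\p_{y'}^\alpha Y_{123}=\delta(y')=\frac{2}{3\sqrt3}\,\delta(t,x)$ and $\p_{y'}^{\alpha}P=0$. Lemma \ref{mob} therefore implies that, inside $\cK_0$ near arc $c$,
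\[
\p_{y'}^{\alpha+\beta}H=-\frac{2}{3\sqrt3}\,(\zeta^\beta\cA_p)(\p_{y'})E .
\]

We compare the most singular terms as $s=t-|x|\to0^+$, with $r=|x|$. By \eqref{Has}, $H\sim a\,r^{-1/2}s^{K+1/2}$, while $E\sim(2\pi)^{-1}(2rs)^{-1/2}$. On these terms $\p_{y_j}$ acts as $\zeta_j\p_s$, with $\zeta_j$ as in \eqref{amp}. The left side has $K+1$ more derivatives than the right side. Hence
\[
\zeta^\alpha a\prod_{i=0}^K\Big(i+\frac12\Big)=-\frac{2}{3\sqrt3}\cdot\frac{1}{2\sqrt2\,\pi}\,\cA_p(\zeta),
\]
which is \eqref{amp}. \qed

\section{The Proof of Theorem \ref{T4}}\label{ein}

For a solution of the reduced Einstein equations, the Bianchi identity gives a homogeneous linear wave equation for the contracted Christoffel symbols. These vanish near $J^-(q)\setminus\{q\}$, and hence near $q$. So the interaction is vacuum.

\subsection{The amplitude}
The reduced equations are covariant under linear changes of coordinates. We may thus assume that the wave coordinates agree with $(t,x,z)$ to first order at $p$. Then \eqref{frozen} is the reduced Einstein system for a perturbation $U$ of the Minkowski metric. Let $\eta_j=\zeta_j\,dy_j$, so that $s_{ij}=2\langle\eta_i,\eta_j\rangle$.

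The $e_j(p)$ satisfy the linearized wave coordinate condition, as one sees from the leading term of this condition for $u_j$. The Bianchi identity, with $s_{ij}\ne0$ and $\langle\zeta,\zeta\rangle\ne0$, shows that the condition holds to all orders for \eqref{formal}. So \eqref{formal} defines a formal vacuum metric which is independent of $z$.

We use the reduction of such metrics to three dimensions \cite{Ge}. Write the metric as $\Lambda^{-1}\gamma+\Lambda(dz+\mathsf A)^2$, where $\gamma$ is a metric and $\mathsf A$ a one-form in the variables $(t,x)$. The vacuum equations say that $\Lambda^2*_\gamma d\mathsf A=d\varpi$ for a function $\varpi$, and that
\[
\Xi=\frac{\Lambda+i\varpi-1}{\Lambda+i\varpi+1}
\]
satisfies
\begin{equation}\label{ernst}
\Box_\gamma\Xi=-\frac{2\bar\Xi\,\gamma^{-1}(d\Xi,d\Xi)}{1-|\Xi|^2},\qquad
\operatorname{Ric}(\gamma)=\frac{2\operatorname{Re}(d\Xi\otimes d\bar\Xi)}{(1-|\Xi|^2)^2}.
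\end{equation}
Expand $\Xi$ and $\gamma$ as in \eqref{formal}, with $\varpi$ having no constant term.

Orient $\R^3$ so that $*(\eta\wedge\om^\perp\cdot dx)=\eta$ for $\eta=dt-\om\cdot dx$. By the gauge condition, $e_j(\p_z,\cdot)$ is orthogonal to $\eta_j$. It follows that $\Xi_j=\kappa_j/2$. The same argument applies to the polar part of $U_{123}$, since $U_I$ is regular at $\langle\zeta,\zeta\rangle=0$ when $|I|\le2$. It gives
\begin{equation}\label{res}
\langle\zeta,\zeta\rangle\,\Xi_{123}=\tfrac12\kappa(\cA_p(\zeta),\om)\qquad\text{at }\zeta=dt-\om\cdot dx.
\end{equation}

The linear terms $\gamma_j$ have vanishing linearized Ricci tensor. In three dimensions they are therefore pure gauge, and a formal diffeomorphism removes them. Since $s_{ij}\ne0$, a second formal diffeomorphism puts the terms $\gamma_{ij}$ in wave gauge. The coefficients of both are regular at $\langle\zeta,\zeta\rangle=0$, so \eqref{res} is unaffected.

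At second order, \eqref{ernst} now gives $\Xi_{ij}=0$ and
\[
\gamma_{ij}=-\frac{4\operatorname{Re}(\Xi_i\bar\Xi_j)}{s_{ij}}\,(\eta_i\otimes\eta_j+\eta_j\otimes\eta_i).
\]
At third order, summing over the three choices of $c$, it gives
\begin{align*}
\langle\zeta,\zeta\rangle\,\Xi_{123}
&=\sum_c\big(\gamma_{ij}(\eta_c,\eta_c)\,\Xi_c-2s_{ij}\,\Xi_i\Xi_j\bar\Xi_c\big)\\
&=-\sum_c\Big(\frac{s_{ic}s_{jc}}{s_{ij}}(\Xi_i\bar\Xi_j+\bar\Xi_i\Xi_j)\Xi_c+2s_{ij}\,\Xi_i\Xi_j\bar\Xi_c\Big).
\end{align*}
On the cone we have $s_{12}+s_{13}+s_{23}=0$. The coefficient of $\Xi_1\Xi_2\bar\Xi_3$ is then
\[
-s_{12}\Big(\frac{s_{23}}{s_{13}}+\frac{s_{13}}{s_{23}}+2\Big)=-\frac{s_{12}^4}{s_{12}s_{13}s_{23}} .
\]
The other two coefficients follow by symmetry. With \eqref{res}, this proves \eqref{grav}.

\subsection{The curvature}
The ratios $[s_{12}:s_{13}:s_{23}]=[\zeta_3^{-1}:\zeta_2^{-1}:\zeta_1^{-1}]$ determine the generator, and they lie on the line $s_{12}+s_{13}+s_{23}=0$. On this line the quartics $s_{12}^4,s_{13}^4,s_{23}^4$ are linearly independent. If $\kappa_1\kappa_2\kappa_3\ne0$, the numerator of \eqref{grav} is thus a nonzero binary quartic, and it has at most four zeros. If the $\kappa_j$ are real, it has none.

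Differentiating \eqref{exp} twice gives the stated expansion of the curvature. The coefficient $\mathcal R$ is a nonzero constant times the Kulkarni--Nomizu product of $ds\otimes ds$ with $r^{-1/2}M^{-1}a$. It is nonzero whenever the restriction of $M^{-1}a$ to $\ker ds$ is nonzero. If \eqref{grav} does not vanish, this holds for small $r$, because $\p_z$ and $\om^\perp\cdot\p_x$ lie in $\ker\zeta$.

The curvature of a vacuum metric satisfies a wave equation $\Box\operatorname{Riem}=\operatorname{Riem}*\operatorname{Riem}$, with a quadratic right side. This equation holds for $u$, and it holds for $V_c$ to infinite order on $\cQ_c$. Subtract the two equations. Since $s$ solves the eikonal equation, the coefficient of $s^{K-5/2}$ gives
\[
2\nabla_{\operatorname{grad}s}\mathcal R+(\Box_{g_c}s)\,\mathcal R=0 .
\]
So $\mathcal R$ is nonzero along the whole generator.

Finally, the metric is of class $C^K$ near such a generator. Along a transversal geodesic, some component of the curvature in a parallel frame has a nonzero term $s_+^{K-3/2}$, and is therefore not of class $C^{K-1}$. This property does not depend on the coordinates. \qed

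\section{Appendix: Two Inequalities}

\begin{lemma}\label{ell}
For $w\in C_0^\infty(\mathbb D)$, with norms in $L^2(\mathbb D)$,
\[
\|\rho\nabla^2w\|+\|\p_\theta^2w\|\le C\big(\|(\rho\Delta+\p_\theta^2)w\|+\|\nabla w\|\big).
\]
\end{lemma}

\begin{proof}
The field $\p_\theta$ commutes with $\rho\Delta$, and $\Delta\rho=-4$. With $w'=\p_\theta w$,
\[
(\rho\Delta w,\p_\theta^2w)=-(\rho\Delta w',w')=\int\rho|\nabla w'|^2+2\int|w'|^2\ge0 .
\]
Hence $\|\rho\Delta w\|^2+\|\p_\theta^2w\|^2\le\|(\rho\Delta+\p_\theta^2)w\|^2$. The identity $\|\nabla^2(\rho w)\|=\|\Delta(\rho w)\|$ and the Poincar\'e inequality give $\|\rho\nabla^2w\|\le\|\rho\Delta w\|+C\|\nabla w\|$.
\end{proof}

\begin{lemma}\label{interp}
Consider words $Z^\alpha$ in finitely many smooth vector fields on $\R^n$, and smooth functions $w$ supported in a fixed compact set. Let $N(j,\mu)=\sum_{|\alpha|\le j}\|Z^\alpha w\|_{H^\mu}$. For $0\le j\le l$ and $R>0$,
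\[
N\big(j,R(1-j/l)\big)\le C\big(N(0,R)+N(l,0)\big).
\]
\end{lemma}

\begin{proof}
We may assume that the vector fields have compact support. For a letter $Z$,
\[
\|ZZ^\alpha w\|_{H^\mu}^2=\big(Z^*\langle D\rangle^{2\mu}ZZ^\alpha w,\ Z^\alpha w\big),
\]
and $Z^*\langle D\rangle^{2\mu}+\langle D\rangle^{2\mu}Z$ is a pseudodifferential operator of order $2\mu$. It follows that, for $j\ge1$ and any $\nu$,
\[
N(j,\mu)^2\le C\,N(j+1,\mu-\nu)\,N(j-1,\mu+\nu).
\]
Take $\nu=R/l$, and put $A_j=N(j,R(1-j/l))$. Then $A_j^2\le CA_{j-1}A_{j+1}$ for $0<j<l$. The sequence $\log A_j+\frac12j^2\log C$ is thus convex, and it attains its maximum at $j=0$ or $j=l$.
\end{proof}

\end{document}
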